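\documentclass{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\Fq{\mathbb{F}_q}
\def\K{\mathbb{F}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Gm{\mathbb{G}_m}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\g{\mathfrak{g}}
\def\m{\mathfrak{m}}
\def\F{{\cal F}}
\def\L{{\cal L}}
\def\E{{\cal E}}
\def\N{{\cal N}}
\def\Q{{\cal Q}}
\def\Oc{{\cal O}}
\def\pD{{}^p\!D}
\def\oX{\overline X}
\def\oG{\overline G}
\def\phi{\varphi}
\def\a{\alpha}
\def\la{\langle}
\def\ra{\rangle}

\title{A Deligne bound for noncommutative Fourier transforms on reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

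This paper establishes square-root cancellation, in the operator norm, for sums of unitary representations of a finite reductive group over a large class of complete intersections of any dimension. It does the same for exponential sums twisted by such representations. The estimates come from a vanishing theorem valid for all perverse sheaves on the group, with no equivariance assumption.

Throughout, $\Fq$ is a finite field of any characteristic $p$, and $\K$ is its algebraic closure. We fix a nontrivial additive character $\psi$ of $\Fq$. Multiplicative characters are denoted by $\kappa$, with $\kappa(0)=0$. The norm $\|\cdot\|$ is always the operator norm.

Let $G$ be a connected reductive group of dimension $n$ over $\Fq$. Regular functions on $G$ will be called polynomials. A polynomial has a {\em Newton polytope}, which lies in the real span of the character lattice of a maximal torus. There is also a notion of a system of polynomials that is {\em nondegenerate at infinity}. For one polynomial this is Kapranov's condition \cite{Kap}, and on a torus it is the classical one. Both notions are defined in subsection \ref{s.newton}. We call a polytope {\em large} if the origin and all the roots of $G$ lie in its interior. Our main result is the following.

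\begin{thm}\label{main}
Let $f_1,\ldots,f_k$, $1\le k\le n$, be polynomials on $G$ over $\Fq$ that have large Newton polytopes and form a system nondegenerate at infinity. Let $\pi$ be any unitary representation of $G(\Fq)$.

{\rm (a)} We have
$$\Big\|\sum_{g\in G(\Fq)}\psi(f_1(g))\,\pi(g)\Big\|\le Cq^{n/2}.$$

{\rm (b)} Suppose in addition that for every $j\le k$ the differentials $df_1,\ldots,df_j$ are linearly independent at all points of $X_j=\{f_1=\ldots=f_j=0\}$. Then
$$\Big\|\sum_{g\in X_k(\Fq)}\pi(g)-q^{-k}\sum_{g\in G(\Fq)}\pi(g)\Big\|\le Cq^{(n-k)/2},$$
and for every nontrivial $\kappa$
$$\Big\|\sum_{g\in G(\Fq)}\kappa(f_1(g))\,\pi(g)\Big\|\le Cq^{n/2}.$$

If $G\subset\GL_N$, the constant $C$ depends only on $N$, on the number and degrees of the equations of $G$, and on the degrees of the $f_j$. In particular, it is independent of $p$, $q$ and $\pi$.
\end{thm}

For given large polytopes, generic polynomials satisfy the hypotheses in all but finitely many characteristics (Remark \ref{generic}). On $\SL_N$ a generic polynomial of degree greater than $N$ has a large Newton polytope (Example \ref{sl}). Applying part (b) to the irreducible representations and to the regular representation gives the next statement.

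\begin{cor}\label{cayley}
Let $X=X_k$ be as in Theorem \ref{main}(b). For every nontrivial irreducible $\pi$,
$$\Big\|\sum_{x\in X(\Fq)}\pi(x)\Big\|\le Cq^{\dim X/2}.$$
For any subsets $A,B\subset G(\Fq)$, the number of pairs $(a,b)\in A\times B$ with $ab^{-1}\in X$ differs from $q^{-k}|A||B|$ by at most $Cq^{\dim X/2}\sqrt{|A||B|}$.
\end{cor}

The exponent is optimal. Indeed, the trivial representation shows that $S=X(\Fq)$ has about $q^{\dim X}$ elements when $\dim X>0$ and $q$ is large. By the Plancherel formula, for some nontrivial irreducible $\pi$ the square of the norm is at least $|S|-|S|^2/|G(\Fq)|$. Thus the bipartite Cayley graphs defined by these complete intersections meet the Ramanujan bound up to a constant factor.

Here is the geometric statement behind part (a). Denote by $\L_\psi(f)$ the Artin--Schreier sheaf of a function $f$, and by $*_!$ and $*_*$ the convolutions on $G$ with and without compact supports.

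\begin{thm}\label{exact}
Let $f$ be a polynomial on $G$ over $\K$ that has a large Newton polytope and is nondegenerate at infinity. Then for every $\ell$-adic perverse sheaf $\F$ on $G$ the natural map
$$\L_\psi(f)[n]*_!\F\to\L_\psi(f)[n]*_*\F$$
is an isomorphism, and both sides are perverse.
\end{thm}

Passing to a generic stalk, we obtain a nonnegativity statement for Euler characteristics.

\begin{cor}\label{euler}
For $f$ and $\F$ as in Theorem \ref{exact} and a generic left translate $z\F$ of $\F$, the groups $H^i_c(G,\L_\psi(f)\otimes z\F)$ vanish for $i\ne0$. In particular, $\chi_c(G,\L_\psi(f)\otimes z\F)\ge0$.
\end{cor}

Theorem \ref{main} is deduced from an estimate for a map from a smooth affine variety to an arbitrary linear group (Theorem \ref{general} in section \ref{s.hyp}). The simplest case of that estimate is an operator-valued form of Deligne's bound \cite[8.4]{W1}.

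\begin{cor}\label{deligne}
Let $f\in\Fq[x_1,\ldots,x_d]$ have degree $\delta$ prime to $p$, and suppose that its leading form defines a smooth hypersurface in $\P^{d-1}$. Let $\gamma:\A^d\to\GL_N$ be a morphism over $\Fq$ such that the entries of $\gamma(x)$ and of $\gamma(x)^{-1}$ have degrees at most $a$ and $b$, where $a+b<\delta$. Then for every unitary representation $\pi$ of $\GL_N(\Fq)$
$$\Big\|\sum_{x\in\Fq^d}\psi(f(x))\,\pi(\gamma(x))\Big\|\le C(d,N,\delta)\,q^{d/2}.$$
\end{cor}

When $G$ is a torus, the irreducible representations are characters, and estimates of this kind are due to A.~Adolphson and S.~Sperber \cite{AS} and to J.~Denef and F.~Loeser \cite{DL}. For perverse sheaves on a torus one has the generic vanishing theorem of O.~Gabber and F.~Loeser \cite{GL} and, over $\C$, the Gauss-Bonnet formula of J.~Franecki and M.~Kapranov \cite{FK}. The arithmetic theory now covers all connected commutative groups \cite{FFK}.

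On a noncommutative group the Gauss-Bonnet formula fails in general. V.~Kiritchenko \cite{Kir} proved it, and with it the nonnegativity of the Euler characteristic, for conjugation-equivariant perverse sheaves on reductive groups. The present paper starts from the question of what survives without equivariance. Our hypotheses force a Gauss map to be finite (Remark \ref{gb}).

For the trivial representation, the sum in Theorem \ref{main}(a) was estimated by L.~Fu and X.~Li \cite{FL}, see also \cite{FLL}. They obtain a much better constant and do not need large polytopes. Exactness of convolution was conjectured for the conjugation-equivariant $\gamma$-sheaves by A.~Braverman and D.~Kazhdan \cite{BK}, and proved for their $D$-module analogs by T.~Gannon and V.~Ginzburg \cite{GG}. For general $\pi$ and functions that are not class functions, the estimates known to us rest on quasirandomness and expansion \cite{Gow,Tao}. They give a power saving rather than square-root cancellation. We do not know whether Theorem \ref{main} remains true for polytopes that are not large, and we do not determine the best constant.

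The proof has two parts. In section \ref{s.norm} we bound the norm of a sum by the perverse amplitude of the corresponding convolution functor. This is the trace method, with the exponent tending to infinity while $q$ stays fixed. In section \ref{s.conv} we show that infinity contributes nothing to the convolution. We deform a point near the boundary by so little that its image in the group hardly moves, while the value of $f$ changes by an arbitrary constant. Such deformations come from ramification theory \cite{AbS}, and the model for the conclusion is the theorem of N.~Katz and G.~Laumon on the Fourier transform \cite{KL}. The point here is that the deformation can be arranged to leave $\F$ untouched, so no information on the ramification of $\F$ is needed. Section \ref{s.hyp} treats hypersurfaces. In section \ref{s.red} we check the required conditions on a compactification of $G$, and this is where the roots enter. Section \ref{s.proof} completes the proofs.

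\section{Preliminaries}

\subsection{Newton polytopes}\label{s.newton}
In this subsection and the next we work over $\K$. Fix a maximal torus $T\subset G$. For a nonzero polynomial $f$ on $G$ write
$$f(g_1tg_2)=\sum_\mu f_\mu(g_1,g_2)\,\mu(t),\qquad g_1,g_2\in G,\ t\in T,$$
where $\mu$ runs over the characters of $T$. The {\em Newton polytope} of $f$ is the convex hull of those $\mu$ for which $f_\mu\ne0$. Let $H$ be its support function, that is, $H(v)=\max\la\mu,v\ra$ over these $\mu$. For a cocharacter $v$ put
$$f^v=\sum_{\la\mu,v\ra=H(v)}f_\mu .$$
This function on $G\times G$ is the leading coefficient of $f(g_1v(s)g_2)$ as $s\to\infty$.

A system $f_1,\ldots,f_k$ is {\em nondegenerate at infinity} if the following holds for every nonzero cocharacter $v$ and every $j\le k$: the differentials $df_1^v,\ldots,df_j^v$ are linearly independent at all points of $G\times G$ where $f_1^v=\ldots=f_{j-1}^v=0$. For $k=1$ this says that the functions $f_1^v$ have no critical points, as in \cite{Kap,FL}. Left and right translations preserve both the Newton polytopes and nondegeneracy.

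\begin{example}\label{sl}
Let $G=\SL_N$, and let $f$ be a polynomial of degree $\delta$ in the matrix entries, with leading form $F$. Suppose that $p\nmid\delta$ and that the hypersurface $F=0$ is transversal to the variety of matrices of rank $r$ for each $r=1,\ldots,N-1$. The functions $f^v$ have the form $F(g_1e_rg_2)$, where $e_r$ is a diagonal projector of such a rank $r$. So $f$ is nondegenerate at infinity. In the usual coordinates with $\sum\lambda_i=0$, its Newton polytope is the simplex $\lambda_i\ge-\delta/N$. It is large exactly when $\delta>N$.
\end{example}

\begin{remark}\label{generic}
Let $G$ be split over $\mathbb{Z}$, and fix large lattice polytopes $\Delta_j$ invariant under the Weyl group. Let $f_j$ be a generic integral combination of matrix coefficients of the representations with highest weights in $\Delta_j$. Over $\C$, Bertini's theorem shows that the zero sets of the $f_j$ are transversal, and so are those of the $f_j^v$. The derivative of $f_j^v$ along the flow $(g_1v(s),g_2)$ is $H_j(v)f_j^v$, and $H_j(v)>0$. This gives the required independence at the points where $f_j^v\ne0$. Only finitely many tuples $(f_j^v)_j$ occur, so all the hypotheses of Theorem \ref{main} hold modulo all but finitely many primes.
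\end{remark}

\subsection{Toroidal compactifications}\label{s.tor}
Let $U$ and $U^-$ be the unipotent radicals of opposite Borel subgroups containing $T$, and let $u_\a$ be the root homomorphisms. Choose a subdivision of the dominant chamber of cocharacters into smooth cones. For a maximal cone $\sigma$, let $T_\sigma\supset T$ be the affine toric variety whose regular characters are the $\mu$ with $\la\mu,\sigma\ra\le0$. It is an affine space.

The subdivision defines a smooth complete $G\times G$-variety $\oG\supset G$ with the following properties. See \cite[Section 6.2]{BrK}, which covers all characteristics.
\begin{itemize}
\item The boundary $\oG\setminus G$ is a divisor with simple normal crossings. Its components $D_v$ correspond to the primitive generators $v$ of the rays.
\item The map $(u^-,t,u)\mapsto u^-tu$ extends to an open embedding $U^-\times T_\sigma\times U\to\oG$. The boundary of $\oG$ pulls back to the toric boundary.
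\item Every boundary point is a $G\times G$-translate of a point $e_v=\lim_{s\to\infty}v(s)\in T_\sigma$, for some $\sigma$ and some nonzero cocharacter $v\in\sigma$.
\end{itemize}

\subsection{Perverse sheaves}\label{s.perv}
By a complex we mean a bounded constructible complex of $\Ql$-sheaves, $\ell\ne p$, on a variety over $\K$. We identify $\Ql$ with $\C$ and omit Tate twists. The perverse $t$-structure is denoted by $(\pD^{\le0},\pD^{\ge0})$. The following facts are in \cite[Sections 4.0--4.2]{BBD}.
\begin{itemize}
\item[(P1)] The stalks of an object of $\pD^{\le\nu}$ lie in degrees at most $\nu$.
\item[(P2)] If $\rho$ is an affine morphism, then $R\rho_*$ preserves $\pD^{\le0}$ and $R\rho_!$ preserves $\pD^{\ge0}$. Restriction to a closed subvariety preserves $\pD^{\le0}$.
\item[(P3)] If the fibers of $\rho$ have dimension at most $r$, then $R\rho_!$ maps $\pD^{\le0}$ to $\pD^{\le r}$.
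\item[(P4)] If $\rho$ is smooth with nonempty connected fibers of dimension $r$, then $\rho^*[r]$ takes simple perverse sheaves to simple perverse sheaves.
\end{itemize}

\subsection{Exponential sums}\label{s.sums}
Let $V$ be a variety over $\Fq$ with a regular function $f$ and an invertible regular function $u$. Let $\L=\L_\psi(f)\otimes\L_\kappa(u)$ be the rank one local system with trace function $\psi(f)\kappa(u)$. Suppose that the geometric cohomology groups $H^i_c(V,\L)$ vanish for $i>w$. Then the trace formula and Deligne's theorem \cite[3.3.1]{W2} give
\begin{equation}\label{weil}
\Big|\sum_{x\in V(\Fq)}\psi(f(x))\kappa(u(x))\Big|\le q^{w/2}\sum_i\dim H^i_c(V,\L).
\end{equation}
Suppose that over $\K$ the variety $V$ is cut out in $\A^{r_1}$ by $r_2$ equations, and that these equations, $f$ and $u$ are polynomials of degree at most $\delta$. Then by a theorem of Katz \cite[Theorem 12]{Katz}
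\begin{equation}\label{betti}
\sum_i\dim H^i_c(V,\L)\le3(3\delta+3)^{r_1+r_2}.
\end{equation}
Neither inequality requires $V$ to be smooth.

\section{The norm of a Fourier transform}\label{s.norm}

In sections \ref{s.norm}--\ref{s.hyp}, $G$ is an arbitrary linear algebraic group. Let $X$ be a smooth affine variety of pure dimension $d$. Suppose we are given a morphism $\gamma:X\to G$, a regular function $f$ and an invertible regular function $u$ on $X$. Put $\L=\L_\psi(f)\otimes\L_\kappa(u)$, and use the same letter for its pullback to $X\times G$. Let $pr:X\times G\to G$ be the projection, and let
$$y:X\times G\to G,\qquad y(x,z)=\gamma(x)^{-1}z.$$
For a complex $\F$ on $G$ put
$$\E(\F)=\L\otimes y^*\F[d],\qquad \Phi(\F)=R\,pr_!\,\E(\F)=(R\gamma_!\L[d])*_!\F.$$
The automorphism $(x,z)\mapsto(x,y(x,z))$ identifies $\E(\F)$ with $\L[d]\boxtimes\F$. Hence $\E(\F)$ is perverse if $\F$ is. Denote by $\Phi'$ the functor obtained by replacing $\gamma(x),f,u$ with $\gamma(x)^{-1},-f,u^{-1}$.

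We say that these data have {\em complexity at most $M$} if the following holds over $\K$. The variety $X$ is cut out in $\A^M$ by at most $M$ equations, and $G\subset\GL_N$ with $N\le M$. The equations of $X$, the functions $f,u$ and the entries of $\gamma$ are polynomials of degree at most $M$. Put $C_M=(3M+6)^{2(M^2+M+1)}$.

\begin{prop}\label{norm}
Suppose that the data are defined over $\Fq$ and have complexity at most $M$. If both $\Phi$ and $\Phi'$ take perverse sheaves to $\pD^{\le\nu}$, then for every unitary representation $\pi$ of $G(\Fq)$
$$\Big\|\sum_{x\in X(\Fq)}\psi(f(x))\kappa(u(x))\,\pi(\gamma(x))\Big\|\le C_M\,q^{(d+\nu)/2}.$$
\end{prop}

\begin{proof}
Consider the element $\xi=\sum\psi(f(x))\kappa(u(x))[\gamma(x)]$ of the group algebra of $G(\Fq)$. For $m\ge1$ let $S_m$ be the coefficient of the identity $e$ in $(\xi^*\xi)^m$. In the regular representation, $(\xi^*\xi)^m$ is a nonnegative operator with trace $|G(\Fq)|S_m$. Every irreducible representation occurs in the regular one, so
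$$\|\pi(\xi)\|^{2m}\le|G(\Fq)|\,S_m.$$
The number $S_m$ is the exponential sum of the sheaf $\L_m=(\L^{-1}\boxtimes\L)^{\boxtimes m}$ over the variety
$$V_m=\{(x_1,\ldots,x_{2m})\in X^{2m}:\ \gamma(x_1)^{-1}\gamma(x_2)\cdots\gamma(x_{2m-1})^{-1}\gamma(x_{2m})=e\}.$$

Let $\delta_e$ be the skyscraper sheaf at $e$. By proper base change, the stalk of $(\Phi'\Phi)^m\delta_e$ at $e$ is $R\Gamma_c(V_m,\L_m)[2md]$. The assumption implies that $\Phi$ and $\Phi'$ map $\pD^{\le i}$ to $\pD^{\le i+\nu}$ for every $i$. So $(\Phi'\Phi)^m\delta_e$ lies in $\pD^{\le2m\nu}$, and (P1) gives
$$H^i_c(V_m,\L_m)=0\quad\mbox{for } i>2m(d+\nu).$$

To bound the Betti numbers, introduce matrix variables $z_j$ and scalar variables $w_j$, $1\le j\le2m$, for the partial products. Put $z_0=e$ and $w_0=1$. Then $V_m$ is defined by the equations of $X$ in each $x_j$, the equation $z_{2m}=e$, and the equations
$$z_j\gamma(x_j)=z_{j-1},\quad w_ju(x_j)=w_{j-1}\qquad(j\mbox{ odd}),$$
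$$z_j=z_{j-1}\gamma(x_j),\quad w_j=w_{j-1}u(x_j)\qquad(j\mbox{ even}).$$
In these variables $\L_m=\L_\psi(\sum(-1)^jf(x_j))\otimes\L_\kappa(w_{2m})$. All degrees are at most $M+1$. The number of variables plus the number of equations is at most $4m(M^2+M+1)+M^2$. Now (\ref{weil}) and (\ref{betti}) yield
$$\|\pi(\xi)\|^{2m}\le3(3M+6)^{M^2}\,|G(\Fq)|\;C_M^{2m}\,q^{m(d+\nu)}.$$
Take the root of degree $2m$ and let $m$ tend to infinity.
\end{proof}

\section{Convolution with an exponential sheaf}\label{s.conv}

In this section everything is over $\K$. Let $\oX$ be a smooth variety, not necessarily complete, that contains $X$ as the complement of a divisor $D$ with simple normal crossings. Let $E$ be an effective divisor whose support is exactly $D$.

We say that $f$ is {\em nondegenerate with respect to $E$} if $f$ is a section of $\Oc(E)$ and $df$, viewed as a section of $\Omega^1_{\oX}(\log D)(E)$, has no zeros on $D$.

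We also need a condition saying that $\gamma$ varies more slowly than $f$. Let $R$ be the local ring of a closed point on a smooth variety, with maximal ideal $\m$. Denote by $G(\m)$ the kernel of the reduction map $G(R)\to G(R/\m)$. Consider two points $x,x'\in\oX(R)$ that send the generic point into $X$ and send the closed point to the same point $x_0\in D$. Let $h$ be a local equation of $E$ at $x_0$. We call $x$ and $x'$ {\em $E$-close} if
\begin{itemize}
\item $\phi(x')\in\phi(x)+h(x)R$ for every function $\phi$ regular at $x_0$,
\item $t(x')\in t(x)(1+h(x)R)$ for a local equation $t$ of each component of $D$ through $x_0$.
\end{itemize}
This does not depend on the choice of local equations. We say that $E$ {\em dominates} $\gamma$ if for all $E$-close pairs the elements $\gamma(x')\gamma(x)^{-1}$ and $\gamma(x)^{-1}\gamma(x')$ lie in $G(\m)$. A priori they are only defined over the fraction field of $R$.

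Nondegeneracy and domination are preserved when $f,\gamma(x)$ are replaced by $-f,\gamma(x)^{-1}$. So whatever we prove about $\Phi$ holds for $\Phi'$ as well. The next lemma shows that on a complete $\oX$ every $\gamma$ is dominated by all sufficiently large $E$.

\begin{lemma}\label{matrix}
Let $G\subset\GL_N$. Suppose that the entries of $\gamma(x)$ and $\gamma(x)^{-1}$ are sections of $\Oc(A)$ and $\Oc(B)$, where $A$ and $B$ are divisors supported on $D$. If $E\ge A+B+D$, then $E$ dominates $\gamma$.
\end{lemma}

\begin{proof}
Let $h_A,h_B$ be local equations of $A,B$, and let $x,x'$ be $E$-close. The matrix $h_A\gamma$ is regular, and $h_A(x')/h_A(x)\in1+h(x)R$. So the entries of $\gamma(x')-\gamma(x)$ lie in $(h/h_A)(x)R$. After multiplication by $\gamma(x)^{-1}$ on either side they lie in $(h/(h_Ah_B))(x)R\subset\m$.
\end{proof}

\begin{prop}\label{clean}
Suppose that $f$ is nondegenerate with respect to $E$ and that $E$ dominates $\gamma$. Let $J:X\times G\to\oX\times G$ be the inclusion. Then for every complex $\F$ on $G$ the natural map $J_!\E(\F)\to RJ_*\E(\F)$ is an isomorphism.
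\end{prop}

\begin{proof}
Write $\E=\E(\F)$. Let $\Lambda$ be the stalk of $RJ_*\E$ at a closed point $(x_0,z_0)$ of $D\times G$. We must show that $\Lambda=0$.

Choose \'etale coordinates $t_1,\ldots,t_d$ centered at $x_0$ on a neighborhood $Y$ of $x_0$, such that $D$ is given by $t_1\cdots t_r=0$ and $E$ by $h=t_1^{m_1}\cdots t_r^{m_r}$. Put $\tau_i=t_i$ for $i\le r$. Put $\tau_i=1$ and $m_i=0$ for $i>r$. The vector fields $\theta_i=\tau_i\,\partial/\partial t_i$ form a basis of the logarithmic vector fields. The function $F=hf$ is regular on $Y$, and $h\,\theta_if=\theta_iF-m_iF$. By nondegeneracy we can fix an index $i$ such that
$$\beta=(\theta_iF-m_iF)(x_0)\ne0.$$

{\em The deformation.} Let $W\subset\A^1\times Y\times Y$ be the scheme of triples $(s,x,x')$ with
$$t_i(x')=t_i(x)+s\,h(x)\tau_i(x),\qquad t_j(x')=t_j(x)\quad(j\ne i).$$
It contains the line $L=\A^1\times\{(x_0,x_0)\}$. The projection $(s,x):W\to\A^1\times Y$ is a base change of the coordinate map, so it is \'etale, and $W$ is smooth. The projection $(s,x')$ is \'etale along $L$, because its Jacobian in the given coordinates is $1+s\,\partial(h\tau_i)/\partial t_i$. This equals $1+s(m_i+1)h$ if $i\le r$, and equals $1$ otherwise.

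Replace $W$ by an open neighborhood of $L$ on which this Jacobian and $1+sh(x)$ are invertible. Then $x$ and $x'$ are smooth morphisms $W\to\oX$, and the preimages of $X$ under them are the same open set $W^\circ$.

Let $R$ be the local ring of $W$ at a closed point of $L$. The points $x,x'\in Y(R)$ agree at the closed point, and their coordinates agree modulo $h(x)$. Since the coordinates are \'etale, $x$ and $x'$ agree modulo $h(x)$. Together with the equations of $W$, this shows that $x$ and $x'$ are $E$-close.

{\em The change of $f$, $u$ and $\gamma$.} The map $\phi\mapsto\phi(x')-\phi(x)$ is a derivation with values in $h(x)R/h(x)^2R$. It is determined by its values on the coordinates. Therefore
$$F(x')\equiv F(x)+s\,h(x)\,(\theta_iF)(x)\pmod{h(x)^2}.$$
We also have $h(x')=h(x)(1+sh(x))^{m_i}$. Dividing, we get
$$f(x')-f(x)\in s\,(\theta_iF-m_iF)(x)+h(x)R.$$
Near $x_0$ the function $u$ is a unit times a Laurent monomial in $t_1,\ldots,t_r$, so $u(x')/u(x)\in1+h(x)R$. Finally, $\gamma(x')\gamma(x)^{-1}\in G(\m)$ because $E$ dominates $\gamma$.

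All this holds at every closed point of $L$. So after shrinking $W$ around $L$ once more, the maps
$$\eta=f(x')-f(x),\qquad\zeta=u(x')/u(x),\qquad c=\gamma(x')\gamma(x)^{-1}$$
extend to morphisms from $W$ to $\A^1$, $\Gm$ and $G$. Their restrictions to $L$ are $\beta s$, $1$ and $e$.

{\em The stalk.} Define two morphisms $p_1,p_2:W\times G\to\oX\times G$ by
$$p_1(w,z)=(x(w),z),\qquad p_2(w,z)=(x'(w),c(w)z).$$
Both are smooth, since $(w,z)\mapsto(w,c(w)z)$ is an automorphism. On $W^\circ\times G$ we have
$$y\circ p_2=\gamma(x')^{-1}cz=\gamma(x)^{-1}z=y\circ p_1.$$
Hence $p_2^*\E\cong p_1^*\E\otimes{\cal M}$ on $W^\circ\times G$, where ${\cal M}=\L_\psi(\eta)\otimes\L_\kappa(\zeta)$. The sheaf ${\cal M}$ is a local system on the whole of $W\times G$. By smooth base change and the projection formula,
$$p_2^*RJ_*\E\cong p_1^*RJ_*\E\otimes{\cal M}.$$
Both $p_1$ and $p_2$ contract $L\times\{z_0\}$ to the point $(x_0,z_0)$. Restricting to this line, we find that the constant complex $\Lambda$ on $\A^1$ is isomorphic to $\Lambda\otimes\L_\psi(\beta s)$. The cohomology with compact support of the former is $\Lambda[-2]$. That of the latter is zero, because $\beta\ne0$. Thus $\Lambda=0$.
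\end{proof}

\begin{cor}\label{texact}
Suppose in addition that $\oX$ is complete. Then the natural map $\Phi(\F)\to R\,pr_*\,\E(\F)$ is an isomorphism, and $\Phi$ takes perverse sheaves to perverse sheaves.
\end{cor}

\begin{proof}
For the first statement, take the direct image of the isomorphism of Proposition \ref{clean} under the proper map $\oX\times G\to G$. The second follows from (P2), since $pr$ is affine.
\end{proof}

\begin{remark}\label{gb}
Here is the relation with the Gauss-Bonnet formula. It is not used in the proofs. The map $c$ can be constructed for every index $i$. Differentiating $c$, and likewise $\gamma(x)^{-1}\gamma(x')$, with respect to $s$ shows that $\gamma^*\omega$ is a section of $\Omega^1_{\oX}(\log D)(E-D)$ for every right- or left-invariant 1-form $\omega$ on $G$. So $df-\gamma^*\omega$ has no zeros on $D$ as a section of $\Omega^1_{\oX}(\log D)(E)$. If $\oX$ is complete, its zero scheme is complete and affine, hence finite. Its length is the degree of the top Chern class of this bundle, which equals $(-1)^d\chi_c(X,\L_\psi(f))$ by the index formula for clean sheaves of rank one \cite{AbS}. For $X=G$ this means that {\em every} fiber of the Gauss map $G\to\g^*$, $g\mapsto g^{-1}df(g)$, is finite, of length equal to the signed Euler characteristic.
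\end{remark}

\section{Hypersurface sections}\label{s.hyp}

To pass from $\psi(f)$ to the hypersurface $f=0$ we sum $\psi(af)$ over $a\ne0$. Estimating the terms separately would lose a factor $q^{1/2}$. The next proposition recovers it.

\begin{prop}\label{hyp}
Suppose that $\oX$ is complete, $f$ is nondegenerate with respect to $E$, and $E$ dominates $\gamma$. Suppose also that $f$ and $df$ have no common zeros on $X$. Let $\Psi$ be the functor of section \ref{s.norm} attached to the variety $X\times\Gm$, the map $(x,a)\mapsto\gamma(x)$ and the sheaf $\L_\psi(af(x))\otimes\L_\kappa(a)$. Then $\Psi$ takes perverse sheaves to $\pD^{\le0}$.
\end{prop}

\begin{proof}
Embed $\Gm$ in the affine line with coordinate $b=1/a$. We first check the hypotheses of Proposition \ref{clean} for the variety $\oX\times\A^1\supset X\times\Gm$, the function $f/b$ and the divisor $\widetilde E=E\times\A^1+\oX\times\{0\}$.

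Let $(x_0,b_0)$ be a boundary point. Let $h$ be a local equation of $E$ at $x_0$, with $h=1$ if $x_0\in X$. Then
$$bh\,d(f/b)=h\,df-hf\,\frac{db}b.$$
If $x_0\in D$, the first term is a nonzero logarithmic covector. If $x_0\in X$, then $df$ or $f$ is nonzero at $x_0$. The two terms lie in complementary subspaces, so $f/b$ is nondegenerate with respect to $\widetilde E$.

Now let $(x,b)$ and $(x',b')$ be $\widetilde E$-close. If $x_0\in D$, then $x$ and $x'$ are $E$-close. If $x_0\in X$, then $\gamma(x)$ and $\gamma(x')$ are points of $G(R)$ with the same reduction. So $\widetilde E$ dominates the map $(x,a)\mapsto\gamma(x)$.

Let $\F$ be perverse, and let $\E$ be the corresponding perverse sheaf $\E(\F)$ on $X\times\Gm\times G$. Consider the projections and inclusions
$$\varpi:X\times\Gm\times G\to\Gm\times G,\qquad\rho:\Gm\times G\to G,$$
$$j:\Gm\times G\to\A^1\times G,\qquad\iota:\{0\}\times G\to\A^1\times G.$$
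Apply Proposition \ref{clean} and take the direct image under the proper map $\oX\times\A^1\times G\to\A^1\times G$. This gives $j_!R\varpi_!\E\cong Rj_*R\varpi_*\E$. Hence $\N=R\varpi_!\E$ coincides with $R\varpi_*\E$, so it is perverse by (P2). Moreover,
$$\iota^*Rj_*\N=0.$$

By (P3) the complex $\Psi(\F)=R\rho_!\N$ lies in $\pD^{\le1}$. Suppose that its perverse cohomology in degree $1$ has a simple quotient $\Q$. By adjunction, the nonzero map $R\rho_!\N\to\Q[-1]$ gives a nonzero map $\N\to\rho^*\Q[1]$. By (P4) this is a surjection of perverse sheaves. Let $\N'$ be its kernel. Since $\iota^*Rj_*\N=0$, we have
$$\iota^*Rj_*\rho^*\Q[1]\cong\iota^*Rj_*\N'[1].$$
The right hand side lies in $\pD^{\le-1}$ by (P2). The left hand side is $\Q[1]\oplus\Q$ by the K\"unneth formula. This contradicts $\Q\ne0$.
\end{proof}

We can now prove the general estimate.

\begin{thm}\label{general}
Let $X,G,\gamma,f,u$ be as in section \ref{s.norm}, defined over $\Fq$ and of complexity at most $M$. Suppose that over $\K$ there are a complete variety $\oX$ and a divisor $E$ as in section \ref{s.conv}, such that $f$ is nondegenerate with respect to $E$ and $E$ dominates $\gamma$. Let $\pi$ be a unitary representation of $G(\Fq)$.

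{\rm (a)} For every $\kappa$,
$$\Big\|\sum_{x\in X(\Fq)}\psi(f(x))\kappa(u(x))\,\pi(\gamma(x))\Big\|\le C_M\,q^{d/2}.$$

{\rm (b)} If $f$ and $df$ have no common zeros on $X$, then
$$\Big\|\sum_{x\in X(\Fq),\ f(x)=0}\pi(\gamma(x))-\frac1q\sum_{x\in X(\Fq)}\pi(\gamma(x))\Big\|\le C_{M+2}\,q^{(d-1)/2},$$
and for every nontrivial $\kappa$
$$\Big\|\sum_{x\in X(\Fq)}\kappa(f(x))\,\pi(\gamma(x))\Big\|\le C_{M+2}\,q^{d/2}.$$
\end{thm}

\begin{proof}
Part (a) follows from Corollary \ref{texact}, applied to $\Phi$ and $\Phi'$, and Proposition \ref{norm} with $\nu=0$.

For part (b), the data of Proposition \ref{hyp} have complexity at most $M+2$. That proposition applies to $\Psi'$ as well, with $\gamma(x)^{-1},-f,\kappa^{-1}$ in place of $\gamma(x),f,\kappa$. So Proposition \ref{norm} gives, for every $\kappa$,
$$\Big\|\sum_{x\in X(\Fq)}\ \sum_{a\in\Fq^*}\kappa^{-1}(a)\psi(af(x))\,\pi(\gamma(x))\Big\|\le C_{M+2}\,q^{(d+1)/2}.$$
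For trivial $\kappa$, the sum over $a$ equals $q-1$ if $f(x)=0$ and $-1$ otherwise. For nontrivial $\kappa$, it equals $\kappa(f(x))$ times a fixed Gauss sum of absolute value $q^{1/2}$. Dividing by $q$ and by $q^{1/2}$ respectively gives the two estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deligne}]
Take $\oX=\P^d$ and $E=\delta D$, where $D$ is the hyperplane at infinity. Where the leading form of $f$ is nonzero, $h\,df$ has a nonzero residue along $D$, because $p\nmid\delta$. Where the leading form vanishes, $h\,df$ is nonzero by the smoothness assumption. Lemma \ref{matrix} shows that $E$ dominates $\gamma$, so Theorem \ref{general}(a) applies.
\end{proof}

\begin{example}
Some condition relating $\gamma$ to $f$ is necessary. If $G$ is the additive group, $\gamma=-f$ and $\pi=\psi$, then every term $\psi(f(x))\pi(\gamma(x))$ equals $1$. Here domination only just fails: for $E$-close points $\gamma(x')-\gamma(x)$ lies in $R$, but need not lie in $\m$.
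\end{example}

\section{Polynomials on a reductive group at infinity}\label{s.red}

From now on $G$ is again reductive. Let $f_1,\ldots,f_k$ be polynomials over $\K$ with large Newton polytopes, and let $H_1,\ldots,H_k$ be the support functions. Choose the subdivision of subsection \ref{s.tor} so that every $H_j$ is linear on every cone. Put
$$E_j=\sum_vH_j(v)D_v.$$
These divisors on $\oG$ are $G\times G$-invariant. All their coefficients are positive, since the origin is interior to the polytopes.

On a maximal cone $\sigma$ the function $H_j$ is given by a character $\lambda_j$. Then $\lambda_j^{-1}$ is an equation of $E_j$ on the chart $U^-\times T_\sigma\times U$. For every character $\mu$ in the Newton polytope of $f_j$, the character $\mu\lambda_j^{-1}$ is regular on $T_\sigma$. Hence $F_j=\lambda_j^{-1}f_j$ is regular on the chart. The same applies to all translates of $f_j$, so $f_j$ is a global section of $\Oc(E_j)$.

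\begin{prop}\label{roots}
Each divisor $E_j$ dominates the identity map of $G$.
\end{prop}

\begin{proof}
Let $x,x'$ be $E_j$-close. A translation by an element of $G(\K)\times G(\K)$ preserves closeness, and it conjugates $x'x^{-1}$ and $x^{-1}x'$ by constant elements. So we may assume that $x$ and $x'$ lie in a chart. Write
$$x=u_1^-t_1u_1,\qquad x'=u_2^-t_2u_2,\qquad h=\lambda_j(t_1)^{-1}\in\m.$$
Here $u_1,u_2\in U(R)$ are congruent modulo $h$, and so are $u_1^-,u_2^-\in U^-(R)$. Each coordinate of the affine space $T_\sigma$ is either a unit at $x_0$ or a local equation of a boundary component. So $\tau=t_2t_1^{-1}$ lies in $T(R)$ and is congruent to $e$ modulo $h$. We have
$$x'x^{-1}=u_2^-\,\tau\,\big(t_1\,u_2u_1^{-1}\,t_1^{-1}\big)\,(u_1^-)^{-1},$$
$$x^{-1}x'=u_1^{-1}\,\big(t_1^{-1}\,(u_1^-)^{-1}u_2^-\,t_1\big)\,\tau\,u_2.$$
It suffices to show that the two factors in large parentheses lie in $G(\m)$.

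Write $u_2u_1^{-1}=\prod u_\a(c_\a)$ and $(u_1^-)^{-1}u_2^-=\prod u_{-\a}(c_{-\a})$. The products are over the positive roots, and $c_{\pm\a}\in hR$. The two factors are then
$$\prod u_\a(\a(t_1)c_\a)\qquad\mbox{and}\qquad\prod u_{-\a}(\a(t_1)c_{-\a}).$$
Since $\a$ is interior to the Newton polytope, $\la\a,v\ra<\la\lambda_j,v\ra$ for all nonzero $v\in\sigma$. So the character $\a\lambda_j^{-1}$ is regular on $T_\sigma$ and vanishes on its boundary. This means that $\a(t_1)h\in\m$, which proves the claim.
\end{proof}

Let $\oX_j\subset\oG$ be the scheme of common zeros of $f_1,\ldots,f_j$, viewed as sections of $\Oc(E_1),\ldots,\Oc(E_j)$. Put $X_0=G$ and $\oX_0=\oG$.

\begin{prop}\label{trans}
Suppose that the system is nondegenerate at infinity, and let $1\le j\le k$. At each of its boundary points, $\oX_{j-1}$ is smooth of codimension $j-1$ and transversal to the boundary stratum through that point. The restriction of $df_j$, viewed as a section of $\Omega^1_{\oX_{j-1}}(\log)(E_j)$, does not vanish at these points.
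\end{prop}

\begin{proof}
After a translation we may assume that the point is $e_v\in T_\sigma$. Let $\mathfrak u^-,\mathfrak t,\mathfrak u,\g$ be the Lie algebras of $U^-,T,U,G$. The chart identifies the logarithmic tangent space of $\oG$ at $e_v$ with $\mathfrak u^-\oplus\mathfrak t\oplus\mathfrak u$. We regard it as the subspace
$$\mathfrak a=(\mathfrak u^-\oplus\mathfrak t)\times\mathfrak u\subset\g\times\g.$$

Let $f$ be any one of the polynomials, and let $\lambda$ and $F=\lambda^{-1}f$ be the corresponding character and function. On the chart $f=\sum f_\mu(u^-,u)\mu(t)$, so
$$\lambda^{-1}df=\sum_\mu\frac\mu\lambda\Big(df_\mu+f_\mu\frac{d\mu}\mu\Big).$$
The value of $\mu/\lambda$ at $e_v$ is $1$ if $\la\mu,v\ra=H(v)$, and $0$ otherwise. Moreover, $f_\mu(g_1t,g_2)=\mu(t)f_\mu(g_1,g_2)$. It follows that $F(e_v)=f^v(e,e)$, and that the value of $\lambda^{-1}df$ at $e_v$ is the restriction to $\mathfrak a$ of the differential of $f^v$ at $(e,e)$.

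We claim that this restriction loses nothing. Recall that $f^v$ is the leading coefficient of $f(g_1v(s)g_2)$, and that $v(s)u_\a(c)v(s)^{-1}=u_\a(s^{\la\a,v\ra}c)$. This gives three invariance properties:
\begin{itemize}
\item $f^v(g_1u_\a(c),g_2)=f^v(g_1,g_2)$ if $\la\a,v\ra>0$,
\item $f^v(g_1,u_\a(c)g_2)=f^v(g_1,g_2)$ if $\la\a,v\ra<0$,
\item $f^v(g_1l,l^{-1}g_2)=f^v(g_1,g_2)$ if $l$ centralizes $v$.
\end{itemize}
Let $\mathfrak s\subset\g\times\g$ be the span of the corresponding tangent vectors at $(e,e)$. It does not depend on $f$, and $df^v$ vanishes on it. Since $v$ is dominant, the root decomposition shows that $\mathfrak a+\mathfrak s=\g\times\g$. Therefore the restrictions of the $df_i^v$ to $\mathfrak a$ satisfy exactly the same linear relations as the $df_i^v$ themselves.

Since $e_v\in\oX_{j-1}$, the functions $f_1^v,\ldots,f_{j-1}^v$ vanish at $(e,e)$. By nondegeneracy and the above, the logarithmic covectors $\lambda_i^{-1}df_i$, $i\le j$, are linearly independent at $e_v$. For $i<j$ we have $F_i(e_v)=0$, so $\lambda_i^{-1}df_i=dF_i$ at $e_v$. Regular 1-forms are independent as logarithmic covectors exactly when their restrictions to the boundary stratum are independent. This proves smoothness and transversality.

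The logarithmic cotangent space of $\oX_{j-1}$ at $e_v$ is the quotient of that of $\oG$ by $dF_1,\ldots,dF_{j-1}$. The image of $\lambda_j^{-1}df_j$ in this quotient is nonzero.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{exact}}\label{s.proof}

First take $X=G$, $\oX=\oG$, $E=E_1$ and $u=1$, and let $\gamma$ be the identity map. Proposition \ref{trans} with $j=1$ says that $f_1$ is nondegenerate with respect to $E$. Proposition \ref{roots} says that $E$ dominates $\gamma$. So Theorem \ref{exact} is a case of Corollary \ref{texact}. Theorem \ref{general} gives Theorem \ref{main}(a) and the second estimate of Theorem \ref{main}(b).

To get Corollary \ref{euler}, apply Theorem \ref{exact} to the pullback of $\F$ under inversion. The stalk of the convolution at $z$ is $R\Gamma_c(G,\L_\psi(f)\otimes z\F)[n]$, and a generic stalk of a perverse sheaf on $G$ is concentrated in degree $-n$.

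It remains to prove the first estimate of Theorem \ref{main}(b). Fix $j$ with $1\le j\le k$. By assumption, $X_{j-1}$ is a smooth affine variety of pure dimension $n-j+1$. By Proposition \ref{trans}, $\oX_{j-1}$ is a smooth compactification of it whose boundary has simple normal crossings, and $f_j$ is nondegenerate with respect to the restriction of $E_j$.

By transversality, local equations of the boundary components of $\oG$ restrict to local equations of the boundary components of $\oX_{j-1}$. So points that are $E_j$-close in $\oX_{j-1}$ are $E_j$-close in $\oG$. By Proposition \ref{roots}, the restriction of $E_j$ dominates the inclusion $X_{j-1}\to G$. Finally, the restriction of $f_j$ to $X_{j-1}$ has no critical points on $X_j$, again by assumption.

Put $\Sigma_j=\sum_{g\in X_j(\Fq)}\pi(g)$. Let $M$ bound the complexity of all the data just described. Theorem \ref{general}(b) gives
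$$\|\Sigma_j-q^{-1}\Sigma_{j-1}\|\le C_{M+2}\,q^{(n-j)/2}.$$
Multiplying by $q^{j-k}$ and adding over $j$, we obtain
$$\|\Sigma_k-q^{-k}\Sigma_0\|\le C_{M+2}\,q^{(n-k)/2}\sum_{j=1}^kq^{(j-k)/2}\le4\,C_{M+2}\,q^{(n-k)/2}.$$
This proves Theorem \ref{main} with $C=4C_{M+2}$.

\begin{thebibliography}{99}

\bibitem{AbS} A. Abbes, T. Saito, {\em The characteristic class and ramification of an $\ell$-adic \'etale sheaf}, Invent. Math. 168 (2007).

\bibitem{AS} A. Adolphson, S. Sperber, {\em Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989); {\em Twisted exponential sums and Newton polyhedra}, J. Reine Angew. Math. 443 (1993).

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BK} A. Braverman, D. Kazhdan, {\em $\gamma$-sheaves on reductive groups}, arXiv:math/0109033.

\bibitem{BrK} M. Brion, S. Kumar, {\em Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

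\bibitem{W1} P. Deligne, {\em La conjecture de Weil I}, Publ. Math. IHES 43 (1974).

\bibitem{W2} P. Deligne, {\em La conjecture de Weil II}, Publ. Math. IHES 52 (1980).

\bibitem{DL} J. Denef, F. Loeser, {\em Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. 106 (1991).

\bibitem{FFK} A. Forey, J. Fres\'an, E. Kowalski, {\em Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem{FK} J. Franecki, M. Kapranov, {\em The Gauss map and a noncompact Riemann-Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000).

\bibitem{FL} L. Fu, X. Li, {\em Hypergeometric ${\cal D}$-modules and exponential sums for reductive groups}, arXiv:2411.11215.

\bibitem{FLL} L. Fu, X. Li, C. Liu, {\em Arithmetic hypergeometric ${\cal D}$-modules and exponential sums on reductive groups}, arXiv:2608.00470.

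\bibitem{GL} O. Gabber, F. Loeser, {\em Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

\bibitem{GG} T. Gannon, V. Ginzburg, {\em Quantization of the universal centralizer and central D-modules}, arXiv:2409.18054.

\bibitem{Gow} W. T. Gowers, {\em Quasirandom groups}, Combin. Probab. Comput. 17 (2008).

\bibitem{Kap} M. Kapranov, {\em Hypergeometric functions on reductive groups}, in: Integrable systems and algebraic geometry (Kobe/Kyoto, 1997), World Scientific, 1998.

\bibitem{Katz} N. Katz, {\em Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem{KL} N. Katz, G. Laumon, {\em Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IHES 62 (1985).

\bibitem{Kir} V. Kiritchenko, {\em A Gauss-Bonnet theorem for constructible sheaves on reductive groups}, Math. Res. Lett. 9 (2002).

\bibitem{Tao} T. Tao, {\em Mixing for progressions in non-abelian groups}, arXiv:1212.2586.

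\end{thebibliography}

\end{document}
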